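# Spectral invariants for hyperbolic and spherical polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Kac's problem for convex polytopes in $\mathbb H^n$ and $\mathbb S^n$, $n\ge3$. We prove that almost every convex polytope is determined, among all convex polytopes, by its Dirichlet spectrum. We also prove that the number of facets is a spectral invariant, and that only finitely many simple polytopes can share a spectrum. In hyperbolic space the heat invariants alone suffice. The reason is that they determine an alternating sum of the complete spectra of the links of all faces.

## 1 Introduction

Let $P$ be a compact convex polytope in hyperbolic space $\mathbb H^n$ or in the unit sphere $\mathbb S^n$, with Dirichlet eigenvalues $0<\lambda_1<\lambda_2\le\dots$. Kac's question [K] asks how much of $P$ these numbers determine. A standard source of information is the heat trace $Z_P(t)=\sum_je^{-\lambda_jt}$. The coefficients of its expansion as $t\searrow0$ are the *heat invariants*.

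Much is known for $n=2$. Watson [Wa] computed all heat invariants of spherical polygons. Uçar [U] did so for hyperbolic polygons, solving the wedge by a generalised Mehler transform. He observed that non-zero curvature makes each vertex contribute to every order, so that the angles can be recovered one after another. It follows that hyperbolic and spherical triangles are spectrally determined. This fails for general convex hyperbolic polygons [GW2]. Later work on corner terms includes [Sch, NRS]. For Euclidean triangles see [GM].

For $n\ge3$ the answer is negative in general. Using the spectra computed in [BB], Urakawa [Ur] found non-congruent isospectral spherical tetrahedra; see also [GW1]. This leaves two forms of Kac's question. *Is a generic polytope determined by its spectrum? Are isospectral sets finite?* For closed hyperbolic surfaces these are theorems of Wolpert [Wo] and McKean [M]. For polytopes with $n\ge3$ we know of no answer to either question, even for tetrahedra. One obstacle is that the contribution of a vertex to the heat trace is a non-local invariant of its link [C], with no closed formula in general.

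We extend Uçar's method so that no closed formula is needed. For $n\ge3$, in both $\mathbb H^n$ and $\mathbb S^n$, we prove the following.

- For every $N$, almost every convex polytope with $N$ facets is determined up to isometry by its spectrum, within the class of all convex polytopes (Theorem 4.8).
- Only finitely many simple polytopes, up to isometry, have a given spectrum (Theorem 4.2).
- The number of facets and the largest dihedral angle of any convex polytope are spectral invariants (Corollary 4.1).
- Every simple polytope is spectrally isolated among convex polytopes. At most 30 convex polytopes have the spectrum of a given tetrahedron (Corollary 4.3).
- The spectrum determines whether a convex polytope is a Coxeter polytope (Corollary 4.9).

In $\mathbb H^n$, "spectrum" can be replaced by "heat invariants" throughout. This is in contrast with $n=2$, where the heat invariants see only the area, the perimeter and the multiset of angles. We do not treat Euclidean polytopes, and finiteness for non-simple polytopes is left open.

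Section 2 collects facts about polytopes and Legendre functions. In Section 3 we compute the heat invariants and extract from the spectrum a function $S_P$. Section 4 recovers the polytope from $S_P$.

## 2 Preliminaries

### 2.1 Polytopes and cones

Let $n\ge3$. We realise $X\in\{\mathbb S^n,\mathbb H^n\}$ in $\mathbb R^{n+1}$ as the unit sphere of a Euclidean form, or as the upper sheet of $\langle p,p\rangle=-1$ for a Lorentzian form.

**Definition 2.1.** A *polytope* is a compact set with non-empty interior of the form
$$P=\{p\in X:\langle p,e_i\rangle\ge0,\ i=1,\dots,N\},\qquad\langle e_i,e_i\rangle=1,$$
with no redundant inequality. If $X=\mathbb S^n$, we require that $P$ contains no pair of antipodal points.

Faces are non-empty and include $P$. For a face $F$, let $d(F)$ be its codimension and $I(F)$ the set of indices of the facets containing it. The polytope is *simple* if $|I(F)|=d(F)$ for all $F$. A *ridge* is a face of codimension two. The ridge with indices $i,j$ has dihedral angle $\gamma\in(0,\pi)$, where $\cos\gamma=-\langle e_i,e_j\rangle$. The *ridges at $F$* are those containing $F$.

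**Definition 2.2.** A *cone* is a non-empty set $C=\{y\in\mathbb R^d:\langle y,e_i\rangle>0,\ i\in I\}$, with finitely many unit vectors $e_i$. For $d\ge2$, write the Dirichlet eigenvalues of its *link* $C\cap\mathbb S^{d-1}$ as $a_j(a_j+d-2)$, with $0\le a_1<a_2\le\dots$. We call the $a_j$ the *exponents* of $C$.

The vectors $e_i$, $i\in I(F)$, span a Euclidean space of dimension $d(F)$ and define a cone $C_F$ in it. For $d(F)\ge2$ we denote its exponents by $a_j(F)$.

**Lemma 2.3.** *A ridge with angle $\gamma$ has exponents $j\pi/\gamma$, $j\ge1$. If $F\subsetneq F'$ and $d(F')\ge2$, then $a_1(F)>a_1(F')$.*

*Proof.* The link at a ridge is an arc of length $\gamma$. For the second claim, $C_F$ is a proper subcone of $C_{F'}\times\mathbb R^{d(F)-d(F')}$. This product carries a positive homogeneous harmonic function of degree $a_1(F')$ vanishing on its boundary, so its first exponent is $a_1(F')$. Now apply strict domain monotonicity. ∎

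**Proposition 2.4.** *A combinatorial equivalence of simple polytopes in $X$ which preserves all dihedral angles is induced by an isometry.*

*Proof.* The angles determine the Gram matrix of the normals at each vertex, so corresponding vertex cones are congruent. For $n=3$ the statement is classical. In $\mathbb S^3$ it is Cauchy's theorem [A, §3.6] for the polar polytopes, whose faces are congruent. In $\mathbb H^3$ it is the rigidity of trivalent convex polyhedra [HR, §4].

For $n>3$, apply this to the three-dimensional faces, whose angles are determined by the vertex cones. Then corresponding edges have equal lengths. Move one polytope so that a pair of corresponding vertices and the normals there coincide. The adjacent vertices then coincide too. At each of them, the one new normal is determined by its inner products with the other $n-1$ normals and by pointing inwards. Continue along the edge graph. ∎

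We also need versions of the inclusion–exclusion formula of Naiman and Wynn [NW] and of the classical Brianchon–Gram relation.

**Lemma 2.5.** *Let $\Pi=\{\ell_i\ge0,\ i\in I\}\subset\mathbb R^d$ be a non-empty polyhedron, with $\ell_i$ affine, and put $\Pi_i=\Pi\cap\{\ell_i=0\}$. Let $p\in\mathbb R^d$, and let $A\ne\emptyset$ satisfy*
$$\{i:\ell_i(p)<0\}\subset A\subset\{i:\ell_i(p)\le0\}.$$
*Then $U=\bigcup_{i\in A}\Pi_i$ is contractible.*

*Proof.* If $p\in\Pi$, then $U$ is star-shaped about $p$. Otherwise, for $w\in\Pi$ let $r(w)$ be the first point of $\Pi$ on the segment from $p$ to $w$. The map $r$ is continuous and has values in $U$. Let $w\in\Pi_i$ with $i\in A$. If $\ell_i(p)<0$, then $r(w)=w$. If $\ell_i(p)=0$, the segment from $w$ to $r(w)$ lies in $\Pi_i$. Hence both $U$ and the convex set $\Pi$ deformation retract onto $r(\Pi)$. ∎

**Lemma 2.6.** *Let $C\subset\mathbb R^d$ be a cone. For $m\in\mathbb R^I$, let $h_i$ be the indicator function of $\{\langle y,e_i\rangle>m_i\}$. There is a family $\mathcal J(m)$ of subsets $J\subset I$, depending measurably on $m$, such that each $(e_i)_{i\in J}$ is linearly independent and, almost everywhere,*
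$$\prod_{i\in I}h_i=\sum_{J\in\mathcal J(m)}\prod_{i\in J}(h_i-1).\tag{1}$$
*If the $e_i$ span $\mathbb R^d$, then also, summing over the faces $F$ of $\overline C$,*
$$\sum_F(-1)^{d(F)}\prod_{i\in I(F)}h_i=\sum_{J\in\mathcal J(m)}\prod_{i\in J}(-h_i).\tag{2}$$

*Proof.* Suppose first that hyperplanes $\langle y,e_i\rangle=m_i$ have a common point only if their normals are independent. Put $\Pi=\{\langle y,e_i\rangle\ge m_i,\ i\in I\}$ and $\Pi_J=\Pi\cap\bigcap_{i\in J}\Pi_i$. Let $\mathcal J(m)$ consist of the $J$ with $\Pi_J\ne\emptyset$. These $\Pi_J$ are the faces of $\Pi$, and $\dim\Pi_J=d-|J|$.

Let $y$ lie on none of the hyperplanes. If $y\in\Pi$, both sides of (1) equal 1. Otherwise the right side is one minus the Euler characteristic of the nerve of $\{\Pi_i:h_i(y)=0\}$. It vanishes by Lemma 2.5 and the nerve theorem.

For (2), apply (1) to each subsystem $I(F)$. Its family is $\{J\in\mathcal J(m):J\subset I(F)\}$, because the other inequalities can be satisfied by adding a large vector from the relative interior of $F$. The faces $F$ with $I(F)\supset J$ are the faces of the recession cone of $\Pi_J$. By Euler's relation, the sum of $(-1)^{\dim F}$ over them is 1 if $\Pi_J$ is bounded, and 0 otherwise. Hence the left side of (2) equals
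$$(-1)^d\!\!\sum_{\substack{J\in\mathcal J(m)\\ \Pi_J\text{ bounded}}}\prod_{i\in J}(h_i-1)=\sum_{J_0\in\mathcal J(m)}\prod_{i\in J_0}(-h_i)\sum_{\substack{J_0\subset J\in\mathcal J(m)\\ \Pi_J\text{ bounded}}}(-1)^{d-|J|}.$$
The inner sum is 1, by Euler's relation for the bounded faces of the line-free polyhedron $\Pi_{J_0}$.

For general $m$, take the first family, in a fixed enumeration, that occurs arbitrarily close to $m$. Both identities pass to the limit off the hyperplanes. ∎

### 2.2 Associated Legendre functions

For $\nu\ge0$, let $L_\nu$ be the Friedrichs extension of
$$-\partial_r^2-\coth r\,\partial_r+\frac{\nu^2}{\sinh^2r}-\frac14$$
in $L^2((0,\infty),\sinh r\,dr)$. The function $\psi_\lambda(r)=\mathsf P^{-\nu}_{-1/2+i\lambda}(\cosh r)$ solves $L_\nu\psi=\lambda^2\psi$, and $\psi_\lambda(r)\sim(r/2)^\nu/\Gamma(\nu+1)$ at $0$.

The generalised Mehler transform $\hat f(\lambda)=\int f\psi_\lambda\sinh r\,dr$ is unitary onto a weighted $L^2$-space on $\lambda>0$, and it turns $L_\nu$ into multiplication by $\lambda^2$ (see [Ko, §2]). We write $\mathsf I,\mathsf K$ for the modified Bessel functions. By [GR, 7.141.5],
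$$\int_0^\infty e^{-z\cosh r}\,\psi_\lambda(r)\sinh^{\nu+1}r\,dr=\sqrt{2/\pi}\;z^{-\nu-1/2}\,\mathsf K_{i\lambda}(z),\qquad z>0.\tag{3}$$

The following measures are closely related to the Hartman–Watson law; see [MY].

**Lemma 2.7.** *For $t>0$ there is a probability measure $\mu_t$ on $(0,\infty)$ with*
$$\int e^{-z(\cosh u-1)}\,d\mu_t(z)=e^{-u^2/4t},\qquad u\ge0.$$
*For every real $b$, the moment $\omega_b(t)=\int z^{-b}d\mu_t(z)$ is finite and has an asymptotic expansion $\omega_b(t)\sim(2t)^b(1+c_1t+c_2t^2+\dots)$ as $t\searrow0$.*

*Proof.* Let $\kappa(w)=\operatorname{arcosh}^2(1+w)$. Its derivative $\kappa'(w)=2\int_0^\infty(\cosh\tau+1+w)^{-1}d\tau$ is completely monotone, and hence so is $e^{-\kappa/4t}$. This function equals 1 at $w=0$ and vanishes at infinity, so Bernstein's theorem gives $\mu_t$. For an integer $l\ge0$ with $b+l>0$,
$$\omega_b(t)=\frac1{\Gamma(b+l)}\int_0^\infty w^{b+l-1}(-\partial_w)^l\,e^{-\kappa(w)/4t}\,dw.$$
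The function $\kappa(w)=2w+\dots$ is analytic at 0 and grows like $\log^2w$. Watson's lemma gives the expansion. ∎

**Lemma 2.8.** *Put $b_z(r,r')=e^{-z\cosh r\cosh r'}\,\mathsf I_\nu(z\sinh r\sinh r')$. The kernel of $e^{-tL_\nu}$ is*
$$(2t)^{-1/2}\int z^{1/2}e^z\,b_z(r,r')\,d\mu_t(z).\tag{4}$$

*Proof.* Write $c,s,c',s'$ for the hyperbolic cosines and sines of $r,r'$. With $L_\nu$ acting in $r$, Bessel's equation gives
$$-(L_\nu+\tfrac14)b_z=\big(\nu^2-2zcc'+z^2(s^2c'^2+c^2s'^2)\big)b_z+zss'(1-2zcc')\,e^{-zcc'}\,\mathsf I_\nu'(zss').$$
This is symmetric in $r$ and $r'$.

Let $B_z$ be the operator with kernel $b_z$. We have $0\le b_z\le e^{-z\cosh(r-r')}$. Near $r'=0$, both $b_z$ and $\psi_\lambda$ are $r'^\nu$ times a smooth even function. So we may integrate by parts without boundary terms, and $B_z\psi_\lambda$ solves $L_\nu\psi=\lambda^2\psi$. It is $O(r^\nu)$ at 0, and is therefore a multiple of $\psi_\lambda$. Letting $r\to0$ and using (3), we find
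$$B_z\psi_\lambda=\sqrt{2/(\pi z)}\;\mathsf K_{i\lambda}(z)\,\psi_\lambda.$$

By the symmetry of $b_z$, the operator $B_z$ multiplies the Mehler transform of any test function by this factor. Since $\mathsf K_{i\lambda}(z)=\int_0^\infty e^{-z\cosh u}\cos(\lambda u)\,du$, Fubini's theorem shows that the continuous kernel (4) has the multiplier
$$(\pi t)^{-1/2}\int_0^\infty e^{-u^2/4t}\cos(\lambda u)\,du=e^{-t\lambda^2}.\qquad∎$$

## 3 Spectral invariants for polytopes

We write $K_U(p;t)$ for the Dirichlet heat kernel of an open set $U$ on the diagonal, extended by zero outside $U$. We put $\rho=(n-1)/2$.

### 3.1 Heat kernel of a cone

Let $C\subset\mathbb R^d$ be a cone and $\beta$ a standard Brownian bridge in $\mathbb R^d$ on $[0,1]$. Put $M_i=\max_s\langle-\beta_s,e_i\rangle$. Then $\operatorname{Prob}\{M_i>r\}=e^{-2r^2}$ for $r\ge0$. The probabilistic formula for the heat kernel reads
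$$K_C\big(y;\tfrac1{2z}\big)=\Big(\frac z{2\pi}\Big)^{d/2}\operatorname{Prob}\{\langle y,e_i\rangle>z^{-1/2}M_i\text{ for all }i\}.\tag{5}$$
For $d\ge2$, let $\varphi_j$ be orthonormal eigenfunctions of the link and $\nu_j=a_j+d/2-1$. Separation of variables gives (see [C], [BS, Lemma 1])
$$K_C\big(R\theta;\tfrac1{2z}\big)=zR^{2-d}e^{-zR^2}\sum_j\mathsf I_{\nu_j}(zR^2)\,\varphi_j(\theta)^2.\tag{6}$$

Fix $v\in\mathbb H^n$, and parametrise $\mathbb H^n$ by $y\in v^\perp\cong\mathbb R^n$ through
$$p=\sqrt{1+|y|^2}\,v+y,\qquad d\mathrm{vol}=(1+|y|^2)^{-1/2}dy.\tag{7}$$
The next theorem takes the place of the wedge formula in [U, §3.1]. For $T=\mathbb H^n$ it is a form of Gruet's formula; see [MY, §3].

**Theorem 3.1.** *Let $T\subset\mathbb H^n$ correspond to a cone $C\subset v^\perp$ under (7). Then*
$$e^{\rho^2t}K_T(p;t)=(2t)^{-1/2}\int z^{-1/2}K_C\big(y;\tfrac1{2z}\big)\,d\mu_t(z).$$

*Proof.* Use polar coordinates $y=\sinh r\cdot\theta$. On functions $\sinh^{1-n/2}(r)f(r)\varphi_j(\theta)$, the Dirichlet Laplacian of $T$ acts as $f\mapsto(L_{\nu_j}+\rho^2)f$. So the left side is $\sinh^{2-n}r\sum_je^{-tL_{\nu_j}}(r,r)\varphi_j(\theta)^2$. Insert (4) and compare with (6) for $R=\sinh r$. All terms are non-negative, so sum and integral can be interchanged. ∎

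**Definition 3.2.** Let $\xi$ be a standard Gaussian vector independent of $\beta$. For $\varepsilon>0$ put
$$q_C(\varepsilon)=\operatorname{Prob}\{\langle\xi,e_i\rangle>\varepsilon M_i\text{ for all }i\in I\}.$$
We use interchangeably the variables $\varepsilon=2\sinh(u/2)$ and $x=e^{-u}\in(0,1)$.

The function $q_C$ depends only on the Gram matrix of the $e_i$. If $I\neq\emptyset$, it tends to 0 as $\varepsilon\to\infty$.

**Proposition 3.3.**

(i) *For $d\ge2$, we have $q_C=\dfrac{(1-x)^{d-1}}{1+x}\displaystyle\sum_jx^{a_j}$.*

(ii) *$q_C$ extends holomorphically to a strip around the real $\varepsilon$-axis.*

(iii) *If the $e_i$ span $\mathbb R^d$, then $q_C(-\varepsilon)=\sum_F(-1)^{d(F)}q_{C_F}(\varepsilon)$, summed over the faces of $\overline C$.*

*Proof.* (i) By (5), $q_C(\varepsilon)=\varepsilon^d\int K_C(y;\frac12)e^{-\varepsilon^2|y|^2/2}dy$. Note that $1+\varepsilon^2/2=\cosh u$. By (6) and [GR, 6.611.4],
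$$q_C=\frac{\varepsilon^d}2\sum_j\int_0^\infty e^{-s\cosh u}\,\mathsf I_{\nu_j}(s)\,ds=\frac{\varepsilon^d}{2\sinh u}\sum_je^{-\nu_ju}.$$
This is the stated formula.

(ii) Let $(e_i)_{i\in J}$ be independent. Put $O_J=\{y:\langle y,e_i\rangle<0,\ i\in J\}$, and let $w_J(m)$ be the vector in the span of these $e_i$ with $\langle w_J(m),e_i\rangle=m_i$. Define
$$g_J(m)=\operatorname{Prob}\{\langle\xi,e_i\rangle<m_i,\ i\in J\}=(2\pi)^{-d/2}\int_{O_J}e^{-\langle y+w_J(m),\,y+w_J(m)\rangle/2}dy.$$
This function is entire, and $|g_J(m)|\le e^{c|\operatorname{Im}m|^2}$. Applying (1) with $m=M$ and $y=\xi/\varepsilon$ gives
$$q_C(\varepsilon)=\mathbb E\sum_{J\in\mathcal J(M)}(-1)^{|J|}g_J(\varepsilon M).\tag{8}$$
Since $M$ has Gaussian tails, the right side is holomorphic for small $|\operatorname{Im}\varepsilon|$.

(iii) By the symmetry of $\xi$, we have $g_J(-m)=\operatorname{Prob}\{\langle\xi,e_i\rangle>m_i,\ i\in J\}$. Replace $\varepsilon$ by $-\varepsilon$ in (8) and apply (2). ∎

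**Definition 3.4.** The *face function* of a polytope $P$ is
$$S_P(\varepsilon)=\sum_F(-1)^{d(F)}q_{C_F}(\varepsilon).$$
It is real analytic on $\mathbb R$ and tends to 1 as $\varepsilon\to+\infty$. We denote its Taylor coefficients at 0 by $\sigma_k(P)$.

### 3.2 Heat invariants for hyperbolic polytopes

Let $P\subset\mathbb H^n$, and put $T_F=\{p:\langle p,e_i\rangle>0,\ i\in I(F)\}$. As in [U, §3.2], we localise with Brownian loops and Kac's principle of not feeling the boundary. This principle states that $K_{\mathbb H^n}-K_U=O(e^{-c/t})$ uniformly on compact subsets of $U$.

**Lemma 3.5.** *On each compact subset of $\mathbb H^n$ we have, uniformly and for some $c>0$,*
$$K_{\operatorname{int}P}(p;t)=\sum_F(-1)^{\dim F}K_{T_F}(p;t)+O(e^{-c/t}).$$

*Proof.* It suffices to work near a point $p_*$. Let $U$ be a ball about $p_*$ which meets only those facet hyperplanes that contain $p_*$. For a loop in $U$, let $A$ be the set of $i$ such that $\langle\cdot,e_i\rangle\le0$ somewhere on the loop. The loop lies in $T_F$ exactly when $I(F)\cap A=\emptyset$, and
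$$\sum_{F:\,I(F)\cap A=\emptyset}(-1)^{\dim F}=\chi(P)-\chi(\text{union of the facets indexed by }A).$$
This equals 1 if $A=\emptyset$. Otherwise it equals 0, by Lemma 2.5 applied to $p_*$ in the Klein model. So the sum is the indicator of the event that the loop lies in $\operatorname{int}P$.

Integrate over loops at $p$ with respect to the conditional Wiener measure of total mass $K_{\mathbb H^n}(p;t)$. The loops which leave $U$ have mass $K_{\mathbb H^n}(p;t)-K_U(p;t)=O(e^{-c/t})$. ∎

**Theorem 3.6.** *For every polytope $P\subset\mathbb H^n$ there is an asymptotic expansion*
$$e^{\rho^2t}Z_P(t)\sim(2t)^{-1/2}\sum_{k=0}^\infty\theta_k\,\omega_{(k-n+1)/2}(t),\qquad t\searrow0,\tag{9}$$
*in which*
$$\theta_k=(-1)^n\,\frac{2^{(k-n)/2}}{\sqrt\pi}\,\Gamma\Big(\frac{k-n+1}2\Big)\,\sigma_k(P)\qquad\text{for all }k\ge n.\tag{10}$$

*Proof.* Fix a face $F$ and use the coordinates (7) with $v\in F$. Then $T_F$ corresponds to the cone $C_F\times\mathbb R^{\dim F}$. For a Schwartz function $f$ on $v^\perp$ and $s>0$, put
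$$\Phi_F(f;s)=\int f(y)\operatorname{Prob}\{\langle y,e_i\rangle>sM_i,\ i\in I(F)\}\,dy.$$
By (1), this equals $\mathbb E\sum_{J\in\mathcal J(M)}(-1)^{|J|}\int_{O_J}f(y+sw_J(M))\,dy$. Taylor's formula in $L^1$ gives, for every $l$ and uniformly in $s>0$,
$$\Phi_F(f;s)=\sum_{k<l}A_{F,k}(f)\,s^k+O(s^l),$$
where
$$A_{F,k}(f)=\frac1{k!}\,\mathbb E\sum_{J\in\mathcal J(M)}(-1)^{|J|}\int_{O_J}\langle w_J(M),\nabla\rangle^kf\,dy.$$
The functional $A_{F,k}$ is defined whenever $\nabla^kf\in L^1$, and $|A_{F,k}(f)|\le c_k\|\nabla^kf\|_{L^1}$.

Let $\eta\in C_c^\infty(\mathbb R)$ equal 1 on $[-1,1]$, and let $p_0$ be the time coordinate of $p\in\mathbb H^n$. For large $R$, the function $\eta(p_0/R)$ equals 1 on $P$. We multiply Lemma 3.5 by it and integrate. Put $f_R(y)=\eta(p_0/R)(1+|y|^2)^{-1/2}$, in the coordinates belonging to each $F$. Theorem 3.1 and (5) give
$$e^{\rho^2t}Z_P(t)=\frac{(2t)^{-1/2}}{(2\pi)^{n/2}}\sum_F(-1)^{\dim F}\int z^{(n-1)/2}\,\Phi_F(f_R;z^{-1/2})\,d\mu_t(z)+O(e^{-c/t}).$$
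By Lemma 2.7, this proves (9) with
$$\theta_k=(2\pi)^{-n/2}\sum_F(-1)^{\dim F}A_{F,k}(f_R).$$
The $k$-th term of (9) begins with $\theta_k(2t)^{(k-n)/2}$. Hence the $\theta_k$ and the heat invariants determine each other. In particular $\theta_k$ does not depend on $R$.

Now let $k\ge n$ and $f_\infty=(1+|y|^2)^{-1/2}$. As a function of $y$, the coordinate $p_0$ is comparable to $1+|y|$, and its $j$-th derivatives are $O((1+|y|)^{1-j})$. Thus $f_\infty-f_R$ vanishes for $|y|<cR$, and its $k$-th derivatives are $O(|y|^{-1-k})$ uniformly in $R$. Their $L^1$-norms are $O(R^{n-1-k})$, so $A_{F,k}(f_R)\to A_{F,k}(f_\infty)$ as $R\to\infty$.

To compute the limit, write
$$f_\infty=\sqrt{2/\pi}\int_0^\infty e^{-b^2/2}f^b\,db,\qquad f^b(y)=e^{-b^2|y|^2/2}.$$
The norm $\|\nabla^kf^b\|_{L^1}$ is a multiple of $b^{k-n}$, so $A_{F,k}$ may be applied under the integral. By Definition 3.2, $\Phi_F(f^b;s)=(2\pi)^{n/2}b^{-n}q_{C_F}(bs)$. Hence $A_{F,k}(f^b)$ is $(2\pi)^{n/2}b^{k-n}$ times the $k$-th Taylor coefficient of $q_{C_F}$. Integrating over $b$ and summing over $F$ gives (10). ∎

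**Corollary 3.7.** *If two polytopes $P,Q\subset\mathbb H^n$ have the same heat invariants, then $S_P=S_Q$.*

*Proof.* By (10) and analyticity, $S_P-S_Q$ is a polynomial. It tends to 0 as $\varepsilon\to+\infty$. ∎

### 3.3 Spherical polytopes

**Theorem 3.8.** *If two polytopes $P,Q\subset\mathbb S^n$ are isospectral, then $S_P=S_Q$.*

*Proof.* The interior of $P$ is the link of a cone $C\subset\mathbb R^{n+1}$. By Proposition 3.3 (i) and (ii), the spectrum of $P$ determines $q_C$ on all of $\mathbb R$. The faces of $\overline C$ are the apex and the cones over the faces of $P$. So Proposition 3.3 (iii) gives $S_P(\varepsilon)=q_C(-\varepsilon)+(-1)^nq_C(\varepsilon)$. ∎

## 4 Consequences for polytopes

We write $P\sim Q$ if $P,Q\subset X$ are polytopes with $S_P=S_Q$. By Section 3, this holds when $P$ and $Q$ are isospectral. In $\mathbb H^n$ it already holds when they have the same heat invariants.

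A facet has $q_{C_F}=x/(1+x)$, by Proposition 3.3 (i) for a half-plane. The same proposition therefore gives
$$\frac{1+x}{1-x}\,S_P=1+\frac{(2-N)x}{1-x}+\sum_{d(F)\ge2}E_F(x),\qquad E_F(x)=(x-1)^{d(F)-2}\sum_jx^{a_j(F)}.\tag{11}$$
The right side is an absolutely convergent series in a discrete set of powers of $x$. Letting $x\to0$ recovers its coefficients successively. The lowest term of $E_F$ is $(-1)^{d(F)}x^{a_1(F)}$.

### 4.1 Finiteness of isospectral sets

**Corollary 4.1.** *If $P\sim Q$, then $P$ and $Q$ have the same number of facets, the same sum $\sum_{d(F)\ge2}E_F$, the same largest dihedral angle, and the same number of ridges with that angle.*

*Proof.* By Lemma 2.3, all exponents in the $E_F$ exceed 1. So the coefficient of $x$ in (11) is $2-N$. By the same lemma, the lowest term of $\sum E_F$ is $k\,x^{\pi/\gamma}$, where $\gamma$ is the largest angle and $k$ is the number of ridges having it. ∎

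Smaller angles can be hidden by cancellation with other faces. But a face can only interfere with angles smaller than all its own. This allows us to recover the angles in decreasing order, in analogy with [U, §3.3].

**Theorem 4.2.** *Let $P\sim Q$ be simple. Suppose there are a combinatorial equivalence and a numbering of the ridges for which the angles $\gamma_k$ of $P$ and $\gamma_k'$ of $Q$ are both non-increasing. Then $P$ and $Q$ are congruent.*

*Consequently, only finitely many simple polytopes, up to isometry, have a given face function. The same holds for a given spectrum.*

*Proof.* Suppose the angles differ. Let $k$ be the first index with $\gamma_k\ne\gamma_k'$, say $\gamma_k>\gamma_k'$.

If all ridges at a face have index less than $k$, then by simplicity its cones in $P$ and $Q$ are congruent. We cancel these terms from the two sums $\sum E_F$. By Lemma 2.3, each remaining face of $Q$ has $a_1\ge\pi/\gamma_k'>\pi/\gamma_k$. Each remaining face of $P$ has $a_1\ge\pi/\gamma_k$, with equality only for ridges, among them the $k$-th. So $x^{\pi/\gamma_k}$ has a positive coefficient on one side and does not occur on the other, a contradiction.

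Hence all angles agree, and Proposition 2.4 applies. Since $N$ is determined, there are only finitely many combinatorial types and numberings. ∎

**Corollary 4.3.**

(i) *If $P$ is simple, every polytope $Q\sim P$ sufficiently close to $P$ in Hausdorff distance is congruent to $P$.*

(ii) *If $P$ is a simplex, at most $\binom{n+1}2!\big/(n+1)!$ congruence classes of polytopes $Q$ satisfy $Q\sim P$. For $n=3$ this number is 30. If $P$ is a regular simplex, there is only one class.*

(iii) *If all dihedral angles of $P$ are at most $\pi/2$, only finitely many congruence classes of polytopes $Q$ satisfy $Q\sim P$.*

*Proof.* (i) Let $Q_k\sim P$ converge to $P$. Each $Q_k$ has $N$ facets. Along a subsequence the normals converge, and the limit inequalities define $P$. So the limits are the $N$ normals of $P$, and $Q_k$ is eventually simple. By Theorem 4.2, the $Q_k$ lie in finitely many congruence classes. Each class is closed, so $Q_k$ is eventually congruent to $P$.

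(ii) By Corollary 4.1, $Q$ is a simplex. The stated number counts the orderings of its ridges modulo relabelling of the facets. If $P$ is regular, Corollary 4.1 determines all angles of $Q$.

(iii) By Corollary 4.1, the angles of $Q$ are at most $\pi/2$. Such polytopes are simple [V]. ∎

### 4.2 Generic polytopes

The tuples $(e_1,\dots,e_N)$ that define a polytope form an open subset of a product of quadrics. The isometry group of $X$ acts freely and properly on it. The quotient is a real analytic manifold $\mathcal M_N$, whose dimension we call $D$. "Almost every" refers to its smooth measure class.

A polytope is *in general position* if any $n+1$ of its normals are linearly independent. It is then simple. For a face $F$, let $\mathcal E(F)$ be the set of pairs of indices in $I(F)$.

We regard sets of pairs as graphs. A graph is *sparse* if each non-empty subgraph has a vertex of degree at most $n$. Graphs with at most six edges are sparse. So is a union of two complete graphs with at most $n$ vertices each.

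Let $\mathcal G_d$ be the convex set of positive definite $d\times d$ matrices with unit diagonal. For $G\in\mathcal G_d$, let $\alpha(G)$ be the first exponent of the cone in $\mathbb R^d$ whose normals have Gram matrix $G$.

**Definition 4.4.** A polytope in general position is *resonant* if there are a face $F$ with $d(F)\ge2$, a set of pairs $\mathcal E\neq\mathcal E(F)$ and a matrix $G\in\mathcal G_d$, $2\le d\le n$, such that:

- $\mathcal E\cup\mathcal E(F)$ is sparse;
- the entries of $G$ above the diagonal are, in some order, the numbers $\langle e_i,e_j\rangle$ with $\{i,j\}\in\mathcal E$;
- $\alpha(G)=a_1(F)$.

A polytope is *generic* if it is in general position and not resonant.

**Lemma 4.5.** *Almost every polytope in $\mathcal M_N$ is generic.*

*Proof.* The map $y\mapsto(\langle y,e_i\rangle)_i$, followed by normalisation, identifies the links for all $G\in\mathcal G_d$ with one fixed simplex. The resulting metrics depend analytically on $G$. The first eigenvalue is simple, so $\alpha$ is real analytic [Ka, Ch. VII]. It is non-constant by domain monotonicity, and it is invariant under permutations of the indices. Hence none of its partial derivatives vanishes identically.

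For a sparse graph, the map $(e_i)\mapsto(\langle e_i,e_j\rangle)$, with $\{i,j\}$ running over its edges, is a submersion at every tuple in general position. Indeed, order the vertices so that each has at most $n$ earlier neighbours $j$. We can then choose the variations $\dot e_i$ successively, with $\langle\dot e_i,e_i\rangle=0$ and with arbitrary values of $\langle\dot e_i,e_j\rangle$.

Now fix one of the finitely many choices of $I(F)$, $\mathcal E$ and the order. Regard $\alpha(G)-a_1(F)$ as an analytic function of independent variables indexed by $\mathcal E\cup\mathcal E(F)$. Its domain is a convex open set containing 0. Some variable occurs in exactly one of the two terms, so the function is non-constant. Its zero set is therefore null, and so is the preimage of this set under the submersion. Finally, almost every tuple is in general position. ∎

**Proposition 4.6.** *If $P\sim Q$ are both generic, then they are congruent.*

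*Proof.* We consider only faces with $d(F)\ge2$. By Definition 4.4, the numbers $a_1(F)$ are pairwise distinct within each polytope. In particular the dihedral angles are pairwise distinct. Let $\operatorname{Ang}(F)$ be the set of angles of the ridges at $F$. Within each polytope, $F\subset F'$ holds if and only if $\operatorname{Ang}(F')\subset\operatorname{Ang}(F)$.

Call a face *matched* if the other polytope has a face with the same set of angles and a congruent cone. Matched faces cancel in the equality of the sums $\sum E_F$.

Suppose there are unmatched faces, and take one with the smallest value of $a_1$. Its lowest term must also occur on the other side. So there are unmatched faces $F$ of $P$ and $F'$ of $Q$ for which $a_1(F)=a_1(F')$ is this smallest value. By Lemma 2.3, all faces strictly containing $F$ or $F'$ are matched. We may assume $d(F)\le d(F')$.

If $d(F')=2$, then $F$ and $F'$ are ridges with the same angle, and so they are matched. Thus $d(F')\ge3$, and all ridges at $F'$ are matched with ridges of $P$. Let $\mathcal E$ be the set of index pairs of these ridges of $P$, and let $G$ be the Gram matrix at $F'$. The entries of $G$ above the diagonal are the numbers $\langle e_i,e_j\rangle$, $\{i,j\}\in\mathcal E$, and $\alpha(G)=a_1(F)$.

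*Case $d(F')=3$.* The graph $\mathcal E\cup\mathcal E(F)$ has at most six edges. Since $P$ is not resonant, $\mathcal E=\mathcal E(F)$. Three angles determine a trihedral cone, so $F$ and $F'$ are matched.

*Case $d(F')\ge4$.* Any three indices in $I(F')$ define a matched face. Hence the bijection $\mathcal E(F')\to\mathcal E$ takes triangles to triangles.

Fix $i\in I(F')$. The images of the edges at $i$ meet pairwise. No three of them form a triangle, because the triangle containing the images of $ij$ and $ik$ is completed by the image of $jk$. So they form a star, and the images of the other edges are then forced. Thus $\mathcal E$ is the complete graph on a set of $d(F')$ indices, and $G$ is the Gram matrix of the corresponding normals of $P$.

Therefore $\mathcal E\cup\mathcal E(F)$ is sparse. Again $\mathcal E=\mathcal E(F)$, so $F$ and $F'$ are matched.

Both cases are contradictory, so all faces are matched. The matching preserves dimension and inclusion. Since $n\ge3$, it includes an isomorphism of the edge graphs. Every isomorphism of the graphs of simple polytopes extends to a combinatorial equivalence [BM]. This equivalence takes each ridge to its partner, since faces are determined by their vertices. Now apply Proposition 2.4. ∎

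It remains to exclude partners which are resonant or not in general position, including all non-simple ones.

**Lemma 4.7.** *For cones in $\mathbb R^d$ whose normals span $\mathbb R^d$, each exponent is a locally Lipschitz function of the normals.*

*Proof.* Choose a vector $p$, a linear form $\ell$ and $c>0$ with the following property. For all systems of normals near the given one, $\langle p,e_i\rangle\ge c$, and $\ell(y)\ge c|y|$ on the cone.

If two such systems differ by at most $\delta$, the map $y\mapsto y+c^{-2}\delta\,\ell(y)p$ takes each cone into the other. It induces a diffeomorphism of the sphere with distortion $1+O(\delta)$. By the min–max principle, the $j$-th eigenvalues of the two links agree up to a factor $1+O(\delta)$. ∎

In particular, $a_j(F)$ is locally Lipschitz on each subset of $\mathcal M_N$ of fixed labelled combinatorial type. To see this, identify the span of the normals at $F$ with $\mathbb R^{d(F)}$ by orthonormalising $d(F)$ independent ones.

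**Theorem 4.8.** *Let $n\ge3$ and $X\in\{\mathbb H^n,\mathbb S^n\}$. For every $N$ and almost every $P\in\mathcal M_N$, each polytope in $X$ isospectral to $P$ is congruent to $P$. If $X=\mathbb H^n$, equality of the heat invariants suffices.*

*Proof.* Every $Q\sim P$ has $N$ facets. Let $\mathcal N\subset\mathcal M_N$ be the null set of non-generic polytopes. By Proposition 4.6, it suffices to show that the simple $P$ with $P\sim Q$ for some $Q\in\mathcal N$ form a null set. We may fix the labelled combinatorial types of $P$ and $Q$, and a numbering of the ridges of $P$ with $\gamma_1\ge\dots\ge\gamma_r$.

All terms contributed by ridges to (11) are positive. So the power $x^{\pi/\gamma_k}$ occurs either in some $E_F$ of $Q$, or in some $E_F$ of $P$ with $d(F)\ge3$. In the second case, Lemma 2.3 shows that all ridges at $F$ have index less than $k$. In both cases
$$\pi/\gamma_k=a_j(F)+m,\qquad j\ge1,\quad m\in\mathbb N_0,$$
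and $a_j(F)$ is a locally Lipschitz function of $Q$, or of $\gamma_1,\dots,\gamma_{k-1}$.

There are countably many ways to choose $(F,j,m)$ for all $k$. For each choice, induction on $k$ expresses $(\gamma_1,\dots,\gamma_r)$ as a locally Lipschitz function of $Q$, defined on a subset of $\mathcal N$. Hence the angle vectors of all the polytopes $P$ in question lie in a set $Y\subset\mathbb R^r$ of $D$-dimensional Hausdorff measure zero.

The simple polytopes of a fixed labelled type form an open subset of $\mathcal M_N$. On it the angle map is analytic, and it is injective by Proposition 2.4. By the constant rank theorem, it has rank $D$ on a dense open set. By analyticity, it is an immersion outside a null set. So the preimage of $Y$ is null. ∎

### 4.3 Applications

A *Coxeter polytope* is one whose dihedral angles are all of the form $\pi/k$ with $k\in\mathbb N$.

**Corollary 4.9.** *If $P$ is a Coxeter polytope and $Q\sim P$, then $Q$ is a Coxeter polytope.*

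*Proof.* As in Corollary 4.3 (iii), both polytopes are simple. If all angles at a face have the form $\pi/k$, its cone is a chamber of a finite reflection group. Eigenfunctions of the link then extend by odd reflection to spherical harmonics, so the exponents are integers. Thus (11) for $P$ contains only integer powers.

Suppose $\gamma$ is the largest angle of $Q$ with $\pi/\gamma\notin\mathbb N$. By Lemma 2.3, the power $x^{\pi/\gamma}$ then has a positive coefficient in (11) for $Q$, a contradiction. ∎

*Remark.* For a Coxeter polytope in $\mathbb H^n$, Steinberg's formula [St] identifies $S_P$ with $1/W(x)$, where $W$ is the growth series of the reflection group. So the face function extends $1/W$ to arbitrary convex polytopes.

For $P\subset\mathbb S^n$, the *sector* $\{rp:0<r<1,\ p\in\operatorname{int}P\}$ is a convex domain in $\mathbb R^{n+1}$.

**Corollary 4.10.** *Let $n\ge3$. For almost every $P\in\mathcal M_N$ with $X=\mathbb S^n$, the sector over $P$ is determined by its Dirichlet spectrum among all sectors over polytopes.*

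*Proof.* The eigenvalues of the sector are the squares of the positive zeros of the Bessel functions $J_{\nu_j}$, where $\nu_j^2=\lambda_j+\rho^2$. The first zero increases strictly with $\nu$, so the lowest eigenvalue determines $\nu_1$. Remove the zeros of $J_{\nu_1}$ and repeat. This recovers the spectrum of $P$, and Theorem 4.8 applies. ∎

*Remark.* Urakawa's tetrahedra [Ur] are the chambers in $\mathbb S^3$ of $A_3\times A_1$ and $I_2(3)\times I_2(4)$. Each has four right dihedral angles, as Corollary 4.1 requires. The other angles are $\pi/3,\pi/3$ and $\pi/3,\pi/4$. So on the sphere "almost every" cannot be replaced by "every". Moreover, Uçar's theorem that the spectrum determines all angles fails for spherical polyhedra.
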